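\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The $L^2$-critical NLS below $L^2$]
{Global well-posedness and scattering below $L^2$ for the $L^2$-critical nonlinear Schr\"odinger equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing $L^2$-critical Schr\"odinger equation in $\R^n$, $n\geq3$, with large data of infinite mass. We prove global well-posedness and scattering in the critical Besov space $\dot B^0_{2,q}(\R^n)$ for $2\le q<q_n$, where $q_n>2$. The case $q=2$ is Dodson's theorem. The proof combines a high-low decomposition with an interaction Morawetz estimate and Strichartz estimates localized in space-time.
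\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the defocusing $L^2$-critical Cauchy problem
\begin{align}
&iu_t+\Delta u=F(u):=|u|^{4/n}u,\qquad x\in\R^n,\ n\geq3,\label{ivp}\\
&u(0,x)=u_0(x),\label{bc}
\end{align}
for data that need not be square integrable. Throughout, $p=2+\frac4n$.

By a solution on an interval $J\ni0$ we mean a function $u\in L^p_{\rm loc}(J;L^p_x)$ with
\[
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}F(u(s))\,ds .
\]
The problem is globally well-posed in a space $\mathcal X$ if every $u_0\in\mathcal X$ has a unique solution on $\R$, and this solution lies in $C(\R;\mathcal X)$ and depends continuously on $u_0$.

The local theory in $L^2$ is due to Cazenave and Weissler \cite{CW}. Solutions in $H^1$ are global because they conserve the mass $\|u\|_{L^2_x}^2$ and the energy
\[
E(u)=\frac12\int|\nabla u|^2dx+\frac1p\int|u|^pdx .
\]
De Silva, Pavlovi\'c, Staffilani and Tzirakis \cite{DPST} used the $I$-method and an interaction Morawetz estimate to prove global well-posedness in $H^s$ for $s>\frac{\sqrt7-1}3$ if $n=3$, and for $s>\frac{-(n-2)+\sqrt{(n-2)^2+8(n-2)}}4$ if $n\geq4$. Tao, Visan and Zhang \cite{TVZ} proved global well-posedness and scattering for radial data in $L^2$, and Dodson \cite{D} did so for all data in $L^2$. Wang \cite{W1} has recently given a direct proof of the two-dimensional version of Dodson's theorem. He also shows that in two dimensions the $H^s$ norm can blow up for every $s<0$. These spaces are supercritical in all dimensions, so it is natural to look instead at scale invariant spaces larger than $L^2$.

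Global solutions of infinite mass are known for small data, see for instance \cite{CVV}, and for large data in the subcritical one-dimensional cubic equation \cite{VV}. For \eqref{ivp}, Dodson's theorem and stability theory allow one to add to $f\in L^2$ a perturbation whose free evolution is small in $L^p_{t,x}$. The permitted size depends on $\|f\|_{L^2}$ in an unknown way, so this does not cover the spaces below. To our knowledge, the following is the first result for all data in a critical space strictly larger than $L^2=\dot B^0_{2,2}$.

\begin{thm}\label{main}
Let $n\geq3$. There is $q_n>2$ such that \eqref{ivp}--\eqref{bc} is globally well-posed in $\dot B^0_{2,q}(\R^n)$ for $2\le q<q_n$. Every solution belongs to $L^p(\R^{1+n})$, and there are $u_\pm\in u_0+L^2$ with
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{L^2_x}=0 .
\end{equation}
\end{thm}

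No smallness or symmetry is assumed. For example, the theorem applies whenever $|\hat u_0(\xi)|=A|\xi|^{-n/2}(1+|\log|\xi||)^{-1/2}$, with any constant $A$ and any phase. Such data have infinite mass both at high and at low frequencies. Theorem \ref{main} follows from a more general statement.

\begin{thm}\label{general}
Let $n\geq3$. There is $\beta=\beta(n)>0$ with the following property. If $u_0$ is a tempered distribution and
\begin{equation}\label{hyp}
e^{it\Delta}u_0\in L^p(\R^{1+n}),\qquad \int_0^1\int_{\R^n}\frac{|e^{it\Delta}u_0|^2}{\log^{2\beta}(2+|x|)}\,dx\,dt<\infty,
\end{equation}
then \eqref{ivp}--\eqref{bc} has a unique global solution. It belongs to $L^p(\R^{1+n})$ and satisfies \eqref{scat} for some $u_\pm\in u_0+L^2$.
\end{thm}

The first condition in \eqref{hyp} is the one used by the perturbative theory. With $\beta=0$, the second would say exactly that $u_0\in L^2$. We do not use Dodson's theorem. The numbers $\beta$ and $q_n-2$ given by the proof are small, and we have not optimized them. We do not address bounds for $\|u\|_{L^p_{t,x}}$ that are uniform on balls of $\dot B^0_{2,q}$.

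The proof has two main ingredients. Both concern an approximate solution $v$ on $[0,T]$ with mass at most $M$ and small energy, and in both the constants are \emph{polynomial} in $M$. The first (Proposition \ref{transv}) says that $|v|^{4/n}$ acts as a small potential on waves of frequency $\gtrsim1$, however large $T$ is. The second (Proposition \ref{plane}) says that $v$ is locally close to a plane wave: there are $\gamma>0$ and a velocity field $b(t,x)$ such that
\begin{equation}\label{introplane}
\big\||v|^{2/n}\big(v(t,x+h)-e^{ib\cdot h}v(t,x)\big)\big\|_{L^2_{t,x}}\le CM^C\langle h\rangle^n(\log T)^{\frac12-\gamma}.
\end{equation}
To prove this we tile space-time by maximal boxes in which $v$ has small mass, apply Strichartz estimates in each box, and sum over the boxes of each size with the interaction Morawetz estimate. There are about $\log T$ sizes. The gain $\gamma$ comes from the refined Strichartz inequality.

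These are combined as follows. A pseudoconformal transformation reduces matters to a bounded time interval and to data with $\|P_{\le N}u_0\|_{L^2}\lesssim(\log N)^\beta$. Among the dyadic frequencies between $2^\ell$ and $2^{2\ell}$ there is one near which the data have size $O(\ell^{\beta-1/2})$. We rescale this frequency to $1$, so that $\log T\sim\ell$, and write $u=v+w$ with $w$ of frequency at least $1$. If $v$ were a plane wave, its energy increment would have no term linear in $w$. By \eqref{introplane}, the actual increment is at most $CM^C\ell^{1/2-\gamma}\ell^{\beta-1/2}$. Since $M\le\ell^{3\beta}$, this tends to zero as $\ell\to\infty$ if $\beta$ is small.

Several ideas are borrowed. The splitting is a continuous-in-time form of Bourgain's high-low method \cite{B}. The interaction Morawetz estimate originates in \cite{CKSTT}, and we use the form found by Planchon and Vega \cite{PV}. Galilean frames defined by the local momentum appear in \cite{D2}. Selecting a frequency by pigeonholing is familiar from \cite{CKSTT2}, frequency envelopes are due to Tao, and the pseudoconformal reduction follows \cite{BC,T}. The closest work in outline is that of Wang \cite{W1,W2}; see also Su and Zhao \cite{SZ}. Wang too combines an almost conserved energy with bilinear virial identities, and his argument contains counterparts of our quantities $Y$ and $\Phi$. Those papers treat polynomial nonlinearities and data of finite mass. Here \eqref{introplane} replaces their multilinear frequency analysis.

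Section 2 fixes notation and proves the Morawetz estimates. Section 3 contains the two main estimates, and Section 4 the almost conservation law. Theorems \ref{main} and \ref{general} are proved in Section 5.

\section{Preliminaries}

Unless otherwise indicated, the constants $C,c>0$ and those implicit in $\lesssim$ depend only on $n$. Given a parameter $M\geq2$, which will bound the mass, we write $A\lap B$ if $A\le CM^CB$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$ and
\[
K(x)=\langle x\rangle^{-n-1},\quad \tau_hf(x)=f(x+h),\quad L=i\partial_t+\Delta,\quad 2^*=\tfrac{2n}{n-2},\quad 2_*=\tfrac{2n}{n+2}.
\]
The symbol $\|\cdot\|_r$ always denotes the \emph{space-time} $L^r$ norm. The spectrum of a function is the support of its spatial Fourier transform.

\subsection{Norms and Strichartz estimates}
On a time interval $J$ let
\[
\cN=L^1_tL^2_x+L^{p'}_{t,x}+L^2_tL^{2_*}_x,\qquad \|w\|_S=\|w\|_{L^\infty_tL^2_x}+\|Lw\|_{\cN}.
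\]
The Strichartz estimates \cite{KT} state that
\begin{equation}\label{str}
\|w\|_p+\|w\|_{L^2_tL^{2^*}_x}\lesssim\|w\|_S\lesssim\inf_{t\in J}\|w(t)\|_{L^2_x}+\|Lw\|_{\cN}.
\end{equation}

A \emph{packet} is a function $\phi$ with $\hat\phi(\xi)=|\omega|^{-1/2}1_\omega(\xi)e^{it_0|\xi|^2-ix_0\cdot\xi}$, where $\omega$ is a dyadic cube and $(t_0,x_0)\in\R^{1+n}$. The refined Strichartz inequality \cite[Proposition 4.24]{KV}, which follows \cite{BV} and rests on Tao's bilinear restriction theorem, says that for some $r>p$
\[
\|e^{it\Delta}f\|_p\lesssim\|f\|_{L^2_x}^{\frac{n+1}{n+2}}\Big(\sup_\omega|\omega|^{\frac p{2r}-\frac12}\|e^{it\Delta}1_\omega(D)f\|_r\Big)^{\frac1{n+2}} .
\]
Interpolating $L^r$ between $L^p$ and $L^\infty$ gives $\theta=\theta(n)\in(0,1)$ such that
\begin{equation}\label{refined}
\|e^{it\Delta}f\|_p\lesssim\|f\|_{L^2_x}^{1-\theta}\sup_{\phi\text{ packet}}|\langle f,\phi\rangle|^\theta .
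\end{equation}

\subsection{Nonlinearity}
For complex $z,w$ we have
\begin{align}
&|F(z)-F(w)|\lesssim(|z|+|w|)^{4/n}|z-w|,\label{F1}\\
&|F(z+w)-F(z)-F(w)|\lesssim|z|^{2/n}|w|\,(|z|^{2/n}+|w|^{2/n}),\label{F2}\\
&\bar z\big(F(z+w)-F(z)\big)=\tfrac p2\overline{F(z)}w+\tfrac2nF(z)\bar w
+O\big(|z|^{\frac4n}|w|^2+|z|^{\frac2n}|w|^{1+\frac p2}\big).\label{F3}
\end{align}
For $|w|\le|z|/2$ the last two follow from Taylor's formula. Otherwise the left side of \eqref{F2} and all the explicit terms in \eqref{F3} are $O(|z||w|^{4/n})$ and $O(|z||w|^{1+4/n})$ respectively, and $|z|\lesssim|z|^{2/n}|w|^{1-2/n}$.

The usual contraction argument in $L^p_{t,x}$ uses only \eqref{str} and \eqref{F1}, and does not need $u_0\in L^2$. If $e^{it\Delta}u_0\in L^p(J\times\R^n)$, it gives the following facts.
\begin{itemize}
\item There is a unique maximal solution in $J$, and $u-e^{it\Delta}u_0$ is continuous in $L^2_x$. It exists on all of $J$ if $\|u\|_p$ stays bounded.
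\item If $\|e^{it\Delta}u_0\|_p$ is small, then $\|u\|_p\le2\|e^{it\Delta}u_0\|_p$.
\item If $\|u\|_p<\infty$, then $u\in L^p_{t,x}$ and $u-e^{it\Delta}u_0\in L^\infty_tL^2_x$ depend continuously on $e^{it\Delta}u_0\in L^p_{t,x}$. If also $J=\R$, then \eqref{scat} holds.
\end{itemize}

\subsection{Littlewood--Paley theory and Besov spaces}
Let $\varphi$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\geq2$. Set $P_{\le\lambda}=\varphi(D/\lambda)$, $P_{>\lambda}=1-P_{\le\lambda}$, $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $P_{>0}=1$. Since $1<p'\le2$, the square function estimate gives
\begin{equation}\label{LP}
\sum_{\lambda\in2^{\mathbb Z}}\|P_\lambda G\|_{p'}^2\lesssim\|G\|_{p'}^2 .
\end{equation}
The space $\dot B^0_{2,q}$ consists of the sums $f=\sum_{\lambda\in2^{\mathbb Z}}f_\lambda$, with $f_\lambda$ of spectrum in $\{\lambda\le|\xi|\le2\lambda\}$, for which the norm $(\sum\|f_\lambda\|_{L^2_x}^q)^{1/q}$ is finite.

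\begin{lem}\label{besov}
Let $2\le q<2/(1-\theta)$ and $\|f\|_{\dot B^0_{2,q}}\le1$. Then $\|e^{it\Delta}f\|_p\lesssim_q1$, and
\[
\|e^{it\Delta}f\|_{L^2([0,1]\times\{|x|\le R\})}\lesssim(\log R)^{\frac12-\frac1q}\qquad(R\geq2).
\]
\end{lem}

\begin{proof}
For $k\geq0$ let $f^k$ be the sum of those $f_\lambda$ with $2^{-k-1}<\|f_\lambda\|_{L^2_x}\le2^{-k}$. Then $\|f^k\|_{L^2_x}\lesssim2^{(k+1)(q/2-1)}$. Every packet satisfies $\sum_\lambda\|\phi_\lambda\|_{L^2_x}\lesssim1$, so $|\langle f^k,\phi\rangle|\lesssim2^{-k}$. By \eqref{refined}, the norms $\|e^{it\Delta}f^k\|_p$ decay geometrically.

For the second bound, the contribution of $f_\lambda$ is $O((R\lambda)^{n/2})$ by Bernstein's inequality, and $O((R/\lambda)^{1/2})$ by local smoothing \cite{CS}. This handles $\lambda<1/R$ and $\lambda>R$. The sum of the other $O(\log R)$ pieces has $L^2_x$ norm $O((\log R)^{1/2-1/q})$ by H\"older's inequality.
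\end{proof}

\subsection{Interaction Morawetz estimates}
Let $I=[0,T_1]$, and let $v\in C(I;H^1)$ solve
\begin{equation}\label{forced}
Lv=F(v)+\Gamma,\qquad\Gamma\in L^1(I;H^1).
\end{equation}
Put $\rho=|v|^2$ and $j=\im(\bar v\nabla v)$. The standard identities, justified by regularization and with summation over $l$, read
\begin{align}
&\partial_t\rho+2\operatorname{div}j=\mathfrak m:=2\im(\bar v\Gamma),\label{mass}\\
&\partial_tj_k+2\partial_l\re(\partial_k\bar v\,\partial_lv)+\partial_k\big(\tfrac2{n+2}|v|^p-\tfrac12\Delta\rho\big)=\mathfrak p_k,\label{mom}\\
&\frac d{dt}E(v)=\im\int\overline{(-\Delta v+F(v))}\,\Gamma\,dx,\label{en}
\end{align}
where $\mathfrak p=2\re(\Gamma\nabla\bar v)-\nabla\re(\bar v\Gamma)$. Let $\Pi=P_{\le1/100}$ and
\[
\Phi=\|\Pi(\bar v\Gamma)\|_1+\|\Pi(\Gamma\nabla\bar v)\|_1,\qquad\text{so that}\quad\|\Pi\mathfrak m\|_1+\|\Pi\mathfrak p\|_1\lesssim\Phi .
\]
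From now on $0<\eps\le(C_0M)^{-C_0}$, where $C_0=C_0(n)$ is sufficiently large.

\begin{defn}
A solution of \eqref{forced} is \emph{slow} on $I$ if
\[
\sup_I\|v(t)\|_{L^2_x}^2\le M,\qquad\sup_IE(v(t))\le\eps^2,\qquad\Phi\le\eps,\qquad\|\Gamma\|_{\cN}\le1 .
\]
\end{defn}

Fix a bounded odd function $\alpha$ on $\R$ such that $\alpha'$ is a nonnegative Schwartz function and $\alpha'\geq1$ on $[-1,1]$. Fix also a nonnegative Schwartz function $\chi$ on $\R^n$ with $\chi\geq1$ for $|x|\le10\sqrt n$. We take both with spectrum in $\{|\xi|\le1/200\}$. When \eqref{mass} and \eqref{mom} are tested against translates of these functions, dilated by a factor at least $1$, the sources may therefore be replaced by $\Pi\mathfrak m$ and $\Pi\mathfrak p$.

\begin{lem}\label{mor}
Let $v$ be slow and $Z(t,x,y)=\bar v(y)\nabla v(x)+v(x)\nabla\bar v(y)$. For $R\geq1$,
\[
\int_I\iint_{|x-y|\le R}\big(|Z|^2+|v(x)|^p\rho(y)\big)\,dx\,dy\,dt\lap R .
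\]
\end{lem}

\begin{proof}
Let $\mathcal M(t)=\sum_k\iint\alpha(\frac{x_k-y_k}R)j_k(x)\rho(y)\,dx\,dy$, so $|\mathcal M|\lesssim M^{3/2}\eps$. We have
\[
|Z_k|^2=\rho(y)|\partial_kv(x)|^2+\rho(x)|\partial_kv(y)|^2+\tfrac12\partial_k\rho(x)\partial_k\rho(y)-2j_k(x)j_k(y).
\]
Using \eqref{mass}, \eqref{mom} and the evenness of $\alpha'$, we find
\[
\mathcal M'=\frac1R\sum_k\iint\alpha'\Big(\frac{x_k-y_k}R\Big)\Big(|Z_k|^2+\frac2{n+2}|v(x)|^p\rho(y)\Big)dx\,dy+\mathcal R,
\]
where $|\mathcal R|\lesssim M(\|\Pi\mathfrak m\|_{L^1_x}+\|\Pi\mathfrak p\|_{L^1_x})$. Now integrate over $I$.
\end{proof}

For a dyadic cube $Q\subset\R^n$ with center $x_Q$ and side $d\geq1$, let $\chi_Q=\chi(\frac{\cdot-x_Q}d)$ and $K_Q=K(\frac{\cdot-x_Q}d)$. Define the local mass $m_Q(t)=\int\chi_Q\rho\,dx$ and, when it is positive,
\[
b_Q(t)=\frac1{m_Q}\int\chi_Q\,j\,dx,\qquad D_Q(t)^2=\int K_Q|(\nabla-ib_Q)v|^2dx+d^{-2}.
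\]

\begin{lem}\label{velocity}
Let $v$ be slow, $d\geq1$ dyadic and $0<\delta\le1$. Then
\[
\sum_{Q\text{ of side }d}\ \int_{\{t\in I:\,m_Q(t)\geq\delta\}}D_Q(t)^2\,dt\lap\delta^{-3}d .
\]
\end{lem}

\begin{proof}
Fix $t$ and $Q$ with $m=m_Q\geq\delta$, and set
\[
\mathcal Z_Q=\iint K_Q(x)K_Q(y)\big(|Z|^2+|v(x)|^p\rho(y)\big)dx\,dy,\qquad z=-\frac1m\int\chi_Q\,v\nabla\bar v .
\]
Then $\im z=b_Q$ and $\int\chi_Q(y)v(y)Z\,dy=m(\nabla-z)v(x)$. By Cauchy--Schwarz, $\int K_Q|(\nabla-z)v|^2\lesssim\mathcal Z_Q/m$. Since $\int\chi_Q\bar v(\nabla-z)v=-2m\re z$, it follows that $|\re z|^2\lesssim\mathcal Z_Q/m^2$. H\"older's inequality gives $\int\chi_Q|v|^p\gtrsim m^{p/2}d^{-2}$, hence $d^{-2}\lesssim m^{-1-p/2}\mathcal Z_Q$. Altogether $D_Q^2\lap\delta^{-3}\mathcal Z_Q$.

Finally $\sum_QK_Q(x)K_Q(y)\lesssim K(\frac{x-y}d)$. Lemma \ref{mor} with $R=2^kd$, $k\geq0$, therefore gives $\sum_Q\int_I\mathcal Z_Q\,dt\lap d$.
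\end{proof}

\section{The main estimates}

If $W\in L^\infty_tL^n_x$, then $\|Ww\|_2\lesssim\|W\|_{L^\infty_tL^n_x}\|w\|_S$ by \eqref{str}. We first improve this when the level sets of $W$ are thin in tubes. For $\nu\in2^{\mathbb Z}$, a \emph{$\nu$-tube with velocity $\xi$} is a set
\[
\mathcal T=\{(t,x):t_0\le t\le t_0+\nu^{-2},\ |x-x_0-2t\xi|\le\nu^{-1}\}.
\]

\begin{lem}\label{tubes}
There is $c_0=c_0(n)\in(0,1)$ with the following property. Let $W\geq0$ satisfy $\|W\|_{L^\infty_tL^n_x}^n\lesssim M$, and put $\Omega_\nu=\{\nu/2<W\le\nu\}$. Let $\lambda\geq0$ and $\delta>0$. Suppose that $|\Omega_\nu\cap\mathcal T|\le\delta|\mathcal T|$ for every $\nu$ and every $\nu$-tube with velocity $|\xi|\geq\lambda$. Then on any time interval
\[
\|W P_{>\lambda}w\|_2\lap\delta^{c_0}\|w\|_S .
\]
\end{lem}

\begin{proof}
We may assume $\delta\le1$. Write $P=P_{>\lambda}$ and $W_\nu=W1_{\Omega_\nu}$.

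\smallskip
\noindent\textbf{Step 1.} We show that, for some $c>0$,
\begin{equation}\label{local}
\|1_JW_\nu e^{it\Delta}Pf\|_2\lap\delta^c\|f\|_{L^2_x}\qquad\text{if }|J|=\nu^{-2}.
\end{equation}
By scaling take $\nu=1$. Let $\Omega=\Omega_1\cap(J\times\R^n)$ and $Af=1_\Omega e^{it\Delta}Pf$. The time slices of $\Omega$ have measure $O(M)$. If $f=A^*g$ with $\|g\|_2=1$, then H\"older's inequality and \eqref{refined} give
\[
\|f\|_{L^2_x}^2\le\|Af\|_2\lap\|e^{it\Delta}f\|_p\lesssim\|f\|_{L^2_x}^{1-\theta}\sup_\phi\|A\phi\|_2^\theta .
\]
So it suffices to prove \eqref{local} for packets $\phi$.

If $P\phi\neq0$, the cube $\omega$ of $\phi$ contains a point $\xi$ with $|\xi|\geq\lambda$. Moreover $P\phi$ is an integral of translates of $\phi$ against a measure of total variation $O(1)$. It is thus enough to bound $\|1_\Omega e^{it\Delta}\phi\|_2$ for packets with such a cube. Let $s$ be the side of $\omega$, and put
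\[
x(t)=x_0+2(t-t_0)\xi,\qquad r(t)=s^{-1}+s|t-t_0|\geq|t-t_0|^{1/2}.
\]
Van der Corput's lemma in each variable gives
\[
|e^{it\Delta}\phi(x)|^2\lesssim r(t)^{-n}\prod_{k=1}^n\Big\langle\frac{x_k-x_k(t)}{r(t)}\Big\rangle^{-2}.
\]
Let $\Lambda\geq1$ and consider $\iint_\Omega|e^{it\Delta}\phi|^2$. The times with $r\le1/\Lambda$ contribute $O(\Lambda^{-2})$, and those with $r\geq\Lambda$ contribute $O(M\Lambda^{-n})$. At the other times, the region $|x-x(t)|\geq\Lambda^2$ contributes $O(\Lambda^{-1})$. What remains is covered by $O(\Lambda^{2n})$ tubes with velocity $\xi$, and contributes $O(\Lambda^{3n}\delta)$. The choice $\Lambda=\delta^{-1/(3n+1)}$ proves \eqref{local}.

\smallskip
\noindent\textbf{Step 2.} We show that if $W'\geq0$ and $\|W'\|_{L^\infty_tL^n_x}\le1$, then
\begin{equation}\label{ret}
\Big\|W(t)\int_{s<t}Pe^{i(t-s)\Delta}W'(s)g(s)\,ds\Big\|_2\lap\delta^{c/8}\|g\|_2 .
\end{equation}
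As in \cite{KT}, decompose $\{s<t\}$ into dyadic Whitney squares $J\times J'$. Let $A_{\nu,\nu',\tau}$ be the part of the operator in \eqref{ret} that comes from $W_\nu$, $W'_{\nu'}$ and the squares of side $\tau$. Each interval occurs in $O(1)$ squares, so it is enough to estimate one square.

Put $a=\nu\sqrt\tau$ and $a'=\nu'\sqrt\tau$. On one square the operator is the product of $1_JW_\nu e^{it\Delta}P$ and the adjoint of $1_{J'}W'_{\nu'}e^{it\Delta}$. By \eqref{str} and unitarity, these have norms $\lap\min(1,a)$ and $\lesssim\min(1,a')$. By \eqref{local}, the first also has norm $\lap\delta^c(1+a)$. In addition, the dispersive estimate bounds the product by
\[
C\tau^{1-n/2}\|W_\nu\|_{L^\infty_tL^2_x}\|W'_{\nu'}\|_{L^\infty_tL^2_x}\lap(aa')^{1-n/2}.
\]
With $\Lambda=\max(a,1/a,a',1/a')$, and since $n\geq3$, we obtain
\[
\|A_{\nu,\nu',\tau}\|\lap\min\big(1,a,a',(aa')^{-1/2}\big)\le\Lambda^{-1/3},\qquad\|A_{\nu,\nu',\tau}\|\lap\delta^c\Lambda .
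\]
A geometric mean gives $\|A_{\nu,\nu',\tau}\|\lap\delta^{c/8}\Lambda^{-1/6}$, and so
\[
\sum_\tau\|A_{\nu,\nu',\tau}\|\lap\delta^{c/8}\min(\nu/\nu',\nu'/\nu)^{1/24}.
\]
The $W_\nu$ have disjoint supports, as do the $W'_{\nu'}$. Schur's test now gives \eqref{ret}.

\smallskip
\noindent\textbf{Step 3.} Every $G\in L^2_tL^{2_*}_x$ equals $W'g$ with $W'=(|G|/\|G(t)\|_{L^{2_*}_x})^{2/(n+2)}$ and $\|g\|_2=\|G\|_{L^2_tL^{2_*}_x}$. So \eqref{ret} handles forcing terms in $L^2_tL^{2_*}_x$. Step 2 applies equally with $P^2$ in place of $P$ and with $s>t$. By $TT^*$ we get $\|We^{it\Delta}Pf\|_2\lap\delta^{c/16}\|f\|_{L^2_x}$. Forcing terms in $L^1_tL^2_x$ are then handled by Minkowski's inequality. Those in $L^{p'}_{t,x}$ are handled by the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, which permits the restriction to $s<t$ because $p'<2$.
\end{proof}

Our first main estimate is stated for the majorant
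\[
v^*=|v|+(K*|v|^2)^{1/2}.
\]
Note that $|k|*|v|\lesssim_kv^*$ for every rapidly decreasing $k$. Put $c_1=c_0/2$.

\begin{prop}\label{transv}
Let $v\in C(I;H^1)$ satisfy $\|v\|_{L^\infty_tL^2_x}^2\le M$, $\|\nabla v\|_{L^\infty_tL^2_x}\lesssim\eps$ and $\partial_t\rho+2\operatorname{div}j=\mathfrak m\in L^1_{t,x}$, with $\|\Pi\mathfrak m\|_1\lesssim1$. Then for $\lambda\geq1/20$,
\[
\|(v^*)^{2/n}P_{>\lambda}w\|_2\lap(\eps/\lambda)^{c_1}\|w\|_S .
\]
In particular this holds when $v$ is slow.
\end{prop}

\begin{proof}
Extend $v$ by zero outside $I$. Let $\mathcal T$ be a tube of radius $r=1/\nu$ and velocity $|\xi|\geq\lambda$, and put $\Theta=r^{-2}\iint_{\mathcal T}\rho$. By H\"older's and Sobolev's inequalities, $\Theta\lesssim r^2\eps^2$.

Let $R=\max(1,r)$, and evaluate $\alpha$ and $\alpha'$ at $(x-x_0-2t\xi)\cdot\xi/(R|\xi|)$. On $I$,
\[
\frac d{dt}\int\alpha\rho=-\frac{2|\xi|}R\int\alpha'\rho+O\Big(\frac{\sqrt M\eps}R+\|\Pi\mathfrak m\|_{L^1_x}\Big).
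\]
Integration in time gives $\Theta\lesssim MR/(\lambda r^2)+M\eps/\lambda$. Hence
\[
\Theta\lesssim\min\Big(r^2\eps^2,\frac{M\max(1,r)}{\lambda r^2}\Big)+\frac{M\eps}\lambda\lesssim M(\eps/\lambda)^{1/2}.
\]
Translates of $\mathcal T$ are tubes with the same velocity, so the same bound holds with $(v^*)^2$ in place of $\rho$. For $W=(v^*)^{2/n}$ we have $(v^*)^2\gtrsim r^{-n}$ on $\Omega_\nu$, while $|\mathcal T|\sim r^{n+2}$. Thus Lemma \ref{tubes} applies with $\delta=CM(\eps/\lambda)^{1/2}$.
\end{proof}

We turn to the approximation by plane waves.

\begin{prop}\label{plane}
There is $\gamma=\gamma(n)\in(0,\frac1{12}]$ with the following property. Let $T\geq4$ be dyadic and let $v$ be slow on $I\subset[0,T]$. Then there is a measurable $b:I\times\R^n\to\R^n$ such that the functions
\[
g_h(t,x)=v(t,x+h)-e^{ib(t,x)\cdot h}v(t,x)
\]
satisfy $\||v|^{2/n}g_h\|_2\lap\langle h\rangle^n(\log T)^{\frac12-\gamma}$ for all $h\in\R^n$.
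\end{prop}

\begin{proof}
Continue $v$ beyond $I$ as an $H^1$ solution of \eqref{ivp}. It remains slow, so we may take $I=[0,T]$. Let $W=|v|^{2/n}$, with level sets $\Omega_\nu$ as before.

\smallskip
\noindent\textbf{Step 1: the boxes.} Let $\eta=\eta(n)>0$ be small. A \emph{box} is a dyadic cube $B=J\times Q\subset[0,T)\times\R^n$ of side $d\in[1,T]$. Call it \emph{light} if $m_Q\le\eta$ at the left endpoint of $J$, and \emph{heavy} otherwise. By \eqref{mass},
\[
\int_J|m_Q'|\,dt\le C(\sqrt M\eps+\Phi)\le\eta/2 .
\]
So $m_Q\le2\eta$ throughout a light box, and $m_Q\geq\eta/2$ throughout a heavy one. Boxes of side $1$ are light, because for them $m_Q\lesssim\eps^2$ by Sobolev's inequality. The maximal light boxes therefore partition $[0,T)\times\R^n$. Let $\mathcal B_d$ be the set of those of side $d$.

Let $B=J\times Q\in\mathcal B_d$. If $d<T$, its parent $J'\times Q'$ is heavy, and we set $b_B=b_{Q'}$ and $D_B=D_{Q'}$. If $d=T$, we set $b_B=0$ and $D_B=\|\nabla v\|_{L^2(4Q)}$. In both cases, for $t\in J$,
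\begin{equation}\label{bB}
|b_B|\le1,\qquad\|(\nabla-ib_B)v\|_{L^2(4Q)}\lesssim D_B .
\end{equation}
We claim that for every $d$,
\begin{equation}\label{sumB}
\sum_{B\in\mathcal B_d}e_B^2\lap1,\quad\text{where}\quad e_B=\Big(\frac1d\int_JD_B^2\Big)^{1/2}+\int_J|b_B'|+\|1_{J\times4Q}\Gamma\|_{\cN}.
\end{equation}
For the first term this is Lemma \ref{velocity} with $\delta=\eta/2$ when $d<T$, and the energy bound when $d=T$. For the third term, the sets $J\times4Q$ have bounded overlap and all exponents in $\cN$ are at most $2$, so the sum is $O(\|\Gamma\|_\cN^2)$. For the second term let $d<T$ and $b=b_{Q'}$. By \eqref{mass} and \eqref{mom},
\begin{align*}
m_{Q'}b_k'=\int\Big[&2\partial_l\chi_{Q'}\re\big(\overline{(\partial_k-ib_k)v}\,\partial_lv\big)+\tfrac2{n+2}\partial_k\chi_{Q'}|v|^p\\
&-\tfrac12\rho\,\partial_k\Delta\chi_{Q'}+\chi_{Q'}(\Pi\mathfrak p_k-b_k\Pi\mathfrak m)\Big]dx .
\end{align*}
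Since $|\nabla|v||\le|(\nabla-ib)v|$, Sobolev's inequality gives
\[
\int K_{Q'}|v|^p\le\|K_{Q'}v\|_{L^{2^*}_x}\|v\|_{L^{2^*}_x}\|v\|_{L^2_x}^{4/n}\lap D_B .
\]
Also $d^{-2}\lesssim D_B$. Hence $|b_B'|\lap d^{-1}D_B+\int\chi_{Q'}(|\Pi\mathfrak p|+|\Pi\mathfrak m|)\,dx$. After integration over $J$, the first summand is bounded by the first term of $e_B$, and the second has sum $O(\Phi)$ over $\mathcal B_d$. This proves \eqref{sumB}. Since $D_B\gtrsim1/d$ for $d<T$, we also get
\begin{equation}\label{count}
\#\mathcal B_d\lap d^2\qquad(d<T).
\end{equation}

\smallskip
\noindent\textbf{Step 2: Strichartz estimates in a box.} Let $B\in\mathcal B_d$ and $|h|\le d$. Let $\zeta_B(x)$ be a smooth cutoff at scale $d$, equal to $1$ on $Q$ and supported in $2Q$. The function $g_B=\tau_hv-e^{ib_B\cdot h}v$ solves
\[
Lg_B=F(\tau_hv)-F(e^{ib_B\cdot h}v)+\tau_h\Gamma-e^{ib_B\cdot h}\Gamma+(b_B'\cdot h)e^{ib_B\cdot h}v .
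\]
Integrating along the segment from $x$ to $x+h$ and using \eqref{bB}, we get $\|g_B\|_{L^2(2Q)}\lesssim|h|D_B$. Since $\nabla-ib_B$ commutes with $\tau_h$, also $\|(\nabla-ib_B)g_B\|_{L^2(2Q)}\lesssim D_B$. Thus $\|g_B\|_{H^1(2Q)}\lesssim\langle h\rangle D_B$, and on $J$
\[
\inf_{t}\|\zeta_Bg_B\|_{L^2_x}+\|[\Delta,\zeta_B]g_B\|_{L^1_tL^2_x}\lesssim\frac{\langle h\rangle}d\int_JD_B\le\langle h\rangle e_B .
\]
Because $B$ is light, \eqref{F1} and H\"older's inequality give
\[
\big\|\zeta_B\big(F(\tau_hv)-F(e^{ib_B\cdot h}v)\big)\big\|_{L^2_tL^{2_*}_x}\lesssim\eta^{2/n}\|\zeta_Bg_B\|_{L^2_tL^{2^*}_x}.
\]
The last norm is finite. We fix $\eta$ so that this term can be absorbed in \eqref{str}, and conclude that
\begin{equation}\label{boxstr}
\|\zeta_Bg_B\|_{S(J)}\lap\langle h\rangle e_B .
\end{equation}

\smallskip
\noindent\textbf{Step 3: the velocity field.} Let $\delta=(\log T)^{-1/6}$ and $d_\nu=\max(1,1/\nu)$. Given $(t,x)\in\Omega_\nu$, let $Q$ be the dyadic cube of side $d_\nu$ containing $x$. Call $(t,x)$ \emph{dense} if $\nu\le1/\delta$ and $m_Q(t)\geq\delta$, and in that case put $b(t,x)=b_Q(t)$. Let $\Sigma$ be the set of all points that are not dense. On $\Sigma$ put $b(t,x)=b_B(t)$, where $B$ is the maximal light box containing $(t,x)$.

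Integration along segments gives, for all $Q$ and $h$,
\[
\int_Q|\tau_hv-e^{ib_Q\cdot h}v|^2\lesssim\langle h\rangle^{n+3}D_Q^2 .
\]
By Lemma \ref{velocity}, the dense points therefore contribute
\begin{equation}\label{dense}
\iint_{\Sigma^c}W^2|g_h|^2\lap\langle h\rangle^{n+3}\sum_{\nu\le1/\delta}\nu^2d_\nu\delta^{-3}\lesssim\langle h\rangle^{n+3}\delta^{-5}.
\end{equation}

Suppose that a ball of radius $1/\nu$ meets the time $t$ slice of $\Sigma\cap\Omega_\nu$. Then $v(t)$ has mass $O(\delta)$ in this ball. Indeed, if $\nu>1/\delta$ the mass is $O(\nu^{-2}\eps^2)$, and otherwise $\chi_Q\geq1$ on the ball for some $Q$ with $m_Q(t)<\delta$. Consequently $|\Sigma\cap\Omega_\nu\cap\mathcal T|\lesssim\delta|\mathcal T|$ for all $\nu$-tubes. We apply Lemma \ref{tubes} with $\lambda=0$ to the weight $W1_\Sigma$ and each function $\zeta_Bg_B$. By \eqref{boxstr} and \eqref{sumB},
\begin{equation}\label{sparse}
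\sum_{d\geq|h|}\sum_{B\in\mathcal B_d}\iint_{\Sigma\cap B}W^2|g_h|^2\lap\langle h\rangle^2\delta^{2c_0}\log T .
\end{equation}

It remains to treat the boxes with $d<|h|$. At each time, $\int W^2|g_h|^2dx\lap1$ by H\"older's and Sobolev's inequalities. If $|h|>T$, the whole space-time integral is therefore $\lap|h|$. If $|h|\le T$, then by \eqref{count} these boxes contribute $\lap\sum_{d<|h|}d^3\lesssim|h|^3$. Together with \eqref{dense} and \eqref{sparse}, this proves the proposition with $\gamma=\min(\frac1{12},\frac{c_0}6)$.
\end{proof}

\section{Almost conservation of the mass and the energy}

Given $v$, we measure a perturbation $w$ by the seminorm
\[
Y(w)=\sup_{y\in\R^n}\|(v^*)^{2/n}\tau_yw\|_2 .
\]

\begin{prop}\label{almost}
Let $T\geq4$ be dyadic and let $v$ be slow on $I\subset[0,T]$, with forcing
\[
\Gamma=P_{\le1}G,\qquad G=F(v+w)-F(v).
\]
Assume that $w$ has spectrum in $\{|\xi|\geq1\}$, that $\|w\|_p\le1$, and that $Y(w)\le1$. Then for $t\in I$,
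\[
\Phi+\big|\|v(t)\|_{L^2_x}^2-\|v(0)\|_{L^2_x}^2\big|+|E(v(t))-E(v(0))|\lap(\log T)^{\frac12-\gamma}\,Y(w).
\]
\end{prop}

\begin{proof}
Write $X=(\log T)^{1/2-\gamma}$, $Y=Y(w)$, $W=|v|^{2/n}$ and $W_h=W+\tau_hW$. Take $b$ and $g_h$ from Proposition \ref{plane}.

\smallskip
\noindent\textbf{Step 1: multipliers.} If $|v(x+h)|\geq2|v(x)|$, then $|g_h(x)|\le3|g_{-h}(x+h)|$. Hence $W_h|g_h|\lesssim W|g_h|+\tau_h(W|g_{-h}|)$ everywhere, and
\begin{equation}\label{Wg}
\|W_hg_h\|_2+\|W_h^2g_h\|_{L^2_tL^{2_*}_x}\lap\langle h\rangle^nX .
\end{equation}
For $\mu\in C_c^\infty(\R^n)$ write $\mu(\xi)=\int k(h)e^{i\xi\cdot h}dh$, so that $\mu(D)=\int k(h)\tau_h\,dh$ with $k$ Schwartz. By \eqref{F1},
\begin{equation}\label{mult}
\begin{aligned}
|\mu(D)v-\mu(b)v|&\le\int|k||g_h|\,dh,\\
|\mu(D)F(v)-\mu(b)F(v)|&\lesssim\int|k|\,W_h^2|g_h|\,dh .
\end{aligned}
\end{equation}
Only finitely many fixed symbols $\mu$ will be used.

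Let $v_\sharp=P_{>1/10}v$. By \eqref{mult} and \eqref{Wg}, $\|P_{>1/10}F(v)-W^2v_\sharp\|_\cN\lap X$. From the equation for $v_\sharp=P_{>1/20}v_\sharp$ and Proposition \ref{transv},
\[
\|v_\sharp\|_S\lap X+\|Wv_\sharp\|_2\lap X+\eps^{c_1}\|v_\sharp\|_S .
\]
This norm is finite and $C_0$ is large, so
\begin{equation}\label{vsharp}
\|v_\sharp\|_S\lap X .
\end{equation}

\smallskip
\noindent\textbf{Step 2: two error bounds.} We have $|G|\lesssim W^2|w|+|w|^{p-1}$. For any function $\phi$, we also have $|\phi|^{1-2/n}|w|^{4/n}\le|\phi|^{p/2}+|w|^{p/2}$. With $W_\phi=W+|\phi|^{2/n}$ it follows that
\[
|\phi G|\lesssim W_\phi|w|\,\big(W_\phi|\phi|+|w|^{p/2}\big),\qquad\|\phi G\|_1\lesssim\|W_\phi w\|_2\big(\|W_\phi\phi\|_2+1\big).
\]
For $\phi=g_h$ we have $W_\phi\lesssim W_h$, so \eqref{Wg} gives
\begin{equation}\label{err1}
\|g_hG\|_1\lap\langle h\rangle^nXY,\qquad\text{and likewise}\quad\|W_h^2g_hw\|_1\lap\langle h\rangle^nXY .
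\end{equation}
By H\"older's inequality we also obtain
\begin{equation}\label{err2}
\|\phi G\|_1\lap XY\qquad\text{whenever }|\phi|\lap v^*\text{ and }\|\phi\|_{L^2_tL^{2^*}_x}\lap X .
\end{equation}

\smallskip
\noindent\textbf{Step 3: the cancellation.} Let $a(t,x)$ be bounded, with spectrum in $\{|\xi|\le1/50\}$, and let $\kappa$ be a multi-index with $|\kappa|\le2$. We claim that
\begin{equation}\label{flux}
\Big|\iint a\,\overline{\partial^\kappa v}\;\Gamma\,dx\,dt\Big|\lap XY\|a\|_\infty .
\end{equation}
Take $\|a\|_\infty=1$ and $\mu(D)=\partial^\kappa P_{\le1/10}$. The integral equals $\iint\overline{P_{\le1}(\bar a\,\partial^\kappa v)}\,G$, and
\[
P_{\le1}(\bar a\,\partial^\kappa v)=\bar a\,\mu(D)v+P_{\le1}(\bar a\,\partial^\kappa P_{\le4}v_\sharp).
\]
By \eqref{vsharp}, the last term satisfies the conditions in \eqref{err2}. In the first term we may replace $\mu(D)v$ by $\mu(b)v$, by \eqref{mult} and \eqref{err1}. Now \eqref{F3} gives
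\[
\iint a\,\bar\mu(b)\bar vG=\frac p2\iint a\,\overline{\mu(b)F(v)}\,w+\frac2n\iint a\,\bar\mu(b)F(v)\,\bar w+O(Y^2+Y).
\]
Using \eqref{mult} and \eqref{err1} again, we replace $\mu(b)F(v)$ by $\mu(D)F(v)$ and $\bar\mu(b)F(v)$ by $\bar\mu(D)F(v)$. The two resulting integrals vanish, because in each of them $w$ or $\bar w$ is integrated against a function with spectrum in $\{|\xi|\le1/4\}$. This proves \eqref{flux}.

\smallskip
\noindent\textbf{Step 4: conclusion.} Taking $a=\Pi a_0$ with $|a_0|\le1$, we get $\Phi\lap XY$ by duality. By \eqref{mass}, the mass changes by at most $2\Phi$.

For the energy we integrate \eqref{en} over $[0,t]$ and write
\[
F(v)=\Pi(W^2)v+\psi,\qquad\psi=\big(W^2-\Pi(W^2)\big)v .
\]
Bernstein's inequality gives $\|\Pi(W^2)\|_\infty\lap1$. So \eqref{flux} bounds the contributions of $\Delta v$ and $\Pi(W^2)v$. The contribution of $\psi$ is at most $\|\phi G\|_1$ with $\phi=P_{\le1}\psi$, and we check the two conditions in \eqref{err2}. First,
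\[
|(W^2-\tau_hW^2)v|\le|F(e^{ib\cdot h}v)-F(\tau_hv)|+(\tau_hW)^2|g_h|\lesssim W_h^2|g_h| .
\]
Hence $\|\phi\|_{L^2_tL^{2^*}_x}\lesssim\|\psi\|_{L^2_tL^{2_*}_x}\lap X$, by Bernstein's inequality and \eqref{Wg}. Second, $W^4\le1+|v|^{2^*}$, so $K*W^4\lesssim1$. By Cauchy--Schwarz, $|\phi|\lap K*(W^2|v|)+K*|v|\lesssim v^*$. This completes the proof.
\end{proof}

\section{Global well-posedness and scattering}

We first treat a bounded time interval.

\begin{prop}\label{finite}
There is $\beta=\beta(n)>0$ with the following property. Let $T_0,A<\infty$, and suppose that
\[
e^{it\Delta}u_0\in L^p([0,T_0]\times\R^n),\qquad\|P_{\le N}u_0\|_{L^2_x}\le A(\log N)^\beta\quad\text{for all }N\geq2 .
\]
Then \eqref{ivp}--\eqref{bc} has a solution in $L^p([0,T_0]\times\R^n)$.
\end{prop}

\begin{proof}
After rescaling and changing $A$, we may take $T_0=1$. Let $\ell$ be a large integer, and set
\[
M=\ell^{3\beta},\qquad\eps=\ell^{-\gamma/4}.
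\]
Only finitely many expressions $CM^C\eps^c$ occur in the argument, and their exponents depend only on $n$. We fix $\beta$ so small that all of them tend to zero as $\ell\to\infty$. In particular $\eps\le(C_0M)^{-C_0}$ for large $\ell$. The size of $\ell$ is allowed to depend on $u_0$.

\smallskip
\noindent\textbf{Step 1: choice of the frequency.} Let $\eta_0=\eta_0(n)>0$ be small. Choose $N_0$ so that $\|e^{it\Delta}P_{>N_0}u_0\|_p\le\eta_0$ on $[0,1]$. Let $U$ be the solution of \eqref{ivp} on $[0,1]$ with data $P_{>N_0}u_0$, so that $\|U\|_p\le2\eta_0$. For dyadic $\lambda$ put $a_\lambda=\|P_\lambda U\|_S$. By \eqref{str} and \eqref{LP},
\[
\sum_{\lambda\le\Lambda}a_\lambda^2\lesssim_A(\log\Lambda)^{2\beta}\qquad(\Lambda\geq2).
\]
Let $\sigma_N=\sum_\lambda\min(\lambda/N,N/\lambda)^{c_1}a_\lambda$. Summing over dyadic $N$ and using Cauchy--Schwarz,
\[
\sum_{2^\ell\le N\le2^{2\ell}}\sigma_N^2\lesssim\sum_\lambda\min(1,2^{2\ell}/\lambda)^{c_1}a_\lambda^2\lesssim_A\ell^{2\beta}.
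\]
For large $\ell$ there is therefore a dyadic $N\in[2^\ell,2^{2\ell}]$ with $\sigma_N\le\sigma:=M\ell^{-1/2}$.

Replace $u$ by $N^{-n/2}u(N^{-2}t,N^{-1}x)$, do the same with $U$ and $u_0$, and keep the notation. The frequency $N$ becomes $1$, and the time interval becomes $[0,T]$ with $T=N^2$ and $\log T\sim\ell$. Write $U_{\rm lo}=P_{\le1}U$ and $U_{\rm hi}=P_{>1}U$. For large $\ell$ we have $U_{\rm hi}(0)=P_{>1}u_0$ and
\begin{equation}\label{U}
\begin{gathered}
\|U_{\rm lo}\|_{L^\infty_tL^2_x}^2\le M,\qquad\|\nabla U_{\rm lo}\|_{L^\infty_tL^2_x}+\|\nabla U_{\rm lo}\|_p\lesssim\sigma\le\eps,\\
\sum_{\lambda\geq2}\lambda^{-c_1}\|P_\lambda U\|_S\le\sigma .
\end{gathered}
\end{equation}
Moreover $P_{\le1}u_0=P_{\le N_0/N}u_0+U_{\rm lo}(0)$ has mass at most $M/2$ and gradient $O(\sigma)$ in $L^2_x$. By the Gagliardo--Nirenberg inequality its energy is $\lap\sigma^2$, hence at most $\eps^2/4$.

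\smallskip
\noindent\textbf{Step 2: the splitting.} Let $u$ be the maximal solution in $[0,T]$. Define $v$ by
\[
Lv=P_{>1}F(v)+P_{\le1}F(u),\qquad v(0)=P_{\le1}u_0 .
\]
By Bernstein's inequality, $P_{\le1}F(u)\in L^{p'}_tH^1_x$ on compact subintervals of the lifespan of $u$. The operator $P_{>1}$ commutes with $\nabla$ and is bounded on every $L^r_x$. So the subcritical $H^1$ theory \cite[Section 4.4]{C} applies without change: $v\in C_tH^1_x$ exists as long as $u$ exists and $\|v\|_{H^1}$ stays bounded.

Put $w=u-v$ and $G=F(v+w)-F(v)$. Then $v$ solves \eqref{forced} with $\Gamma=P_{\le1}G$. Also $Lw=P_{>1}G$ and $w(0)=P_{>1}u_0$, so $w$ has spectrum in $\{|\xi|\geq1\}$. The remainder $r=w-U_{\rm hi}$ satisfies
\[
Lr=P_{>1}\big(G-F(U)\big),\qquad r(0)=0 .
\]

\smallskip
\noindent\textbf{Step 3: the bootstrap.} Let $I=[0,T_1]$ be an interval on which $u$ and $v$ exist, and suppose that
\begin{equation}\label{boot}
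v\text{ is slow on }I,\qquad\|r\|_p\le\eta_0 .
\end{equation}
This holds for small $T_1$, and all the quantities involved are continuous in $T_1$. We shall improve each of the bounds. Note that $\|w\|_p\lesssim\eta_0$, and that $\|r\|_S$ is finite because $Lr\in L^{p'}_{t,x}$.

We apply Proposition \ref{transv} to the translates of $P_\lambda U=P_{>\lambda/4}P_\lambda U$, $\lambda\geq2$, and of $r=P_{>1/2}r$. By \eqref{U},
\begin{equation}\label{Yw}
Y(w)\lap\sigma+\eps^{c_1}\|r\|_S .
\end{equation}
That proposition also applies with $U_{\rm lo}$ in place of $v$, because the mass source $2\im(\overline{U_{\rm lo}}P_{\le1}F(U))$ has $L^1_{t,x}$ norm $O(\|U\|_p^p)$. Hence
\begin{equation}\label{lohi}
\||U_{\rm lo}|^{2/n}U_{\rm hi}\|_2\lap\sigma .
\end{equation}
Now write $G-F(U)=G_1+G_2-G_3-F(U_{\rm lo})$, where
\begin{gather*}
G_1=F(v+w)-F(v)-F(w),\qquad G_2=F(w)-F(U_{\rm hi}),\\
G_3=F(U)-F(U_{\rm lo})-F(U_{\rm hi}).
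\end{gather*}
Multiplication by $|v|^{2/n}$ maps $L^2_{t,x}$ to $L^2_tL^{2_*}_x$ with norm at most $M^{1/n}$. Multiplication by $|f|^{2/n}$ maps $L^2_{t,x}$ to $L^{p'}_{t,x}$ with norm at most $\|f\|_p^{2/n}$. So \eqref{F2} and \eqref{lohi} give
\[
\|G_1\|_\cN\lap Y(w),\qquad\|G_3\|_{p'}\lap\sigma .
\]
By \eqref{F1}, $\|G_2\|_{p'}\lesssim\eta_0^{4/n}\|r\|_S$, with a constant independent of $M$. Finally,
\[
\|P_{>1}F(U_{\rm lo})\|_{p'}\lesssim\|\nabla F(U_{\rm lo})\|_{p'}\lesssim\|U_{\rm lo}\|_p^{4/n}\|\nabla U_{\rm lo}\|_p\lesssim\sigma .
\]
Combining these bounds with \eqref{str} and \eqref{Yw}, we get
\[
\|r\|_S\le CM^C\sigma+\big(CM^C\eps^{c_1}+C\eta_0^{4/n}\big)\|r\|_S .
\]
For small $\eta_0$ and large $\ell$ it follows that $\|r\|_S+Y(w)\lap\ell^{-1/2}$. In particular $\|r\|_p\le\eta_0/2$, $Y(w)\le1$ and
\[
\|\Gamma\|_\cN\le C\|G_1\|_\cN+C\|w\|_p^{p-1}\le1/2 .
\]
By Proposition \ref{almost}, $\Phi$ and the increments of the mass and energy of $v$ are
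\[
\lap\ell^{\frac12-\gamma}\ell^{-\frac12}=\eps^4 ,
\]
and so they are at most $\eps^2/4$ for large $\ell$. This improves every bound in \eqref{boot}.

By continuity, $v$ exists and \eqref{boot} holds throughout the lifespan of $u$ in $[0,T]$. There we have $\|u\|_p\le\|v\|_p+\|w\|_p\le(pT\eps^2)^{1/p}+1$. Hence $u$ exists on all of $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $\beta$ from Proposition \ref{finite}. The solution exists near $t=0$, and $u(t)-e^{it\Delta}u_0\in L^2_x$. By \eqref{hyp} and Fubini's theorem, there is a time $t_*$ in its lifespan at which $\log^{-\beta}(2+|x|)u(t_*)\in L^2_x$. The free evolution of $u(t_*)$ still lies in $L^p(\R^{1+n})$. After a time translation we may thus assume
\[
\log^{-\beta}(2+|x|)\,u_0\in L^2_x .
\]
By time reversal it suffices to consider $t\geq0$. Fix $t_1>0$ in the lifespan, and write $u(t_1)=e^{it_1\Delta}f$ with $f\in u_0+L^2$.

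Consider the pseudoconformal transformation
\[
\mathcal Cu(s,y)=t^{n/2}e^{-it|y|^2/4}u(t,ty),\qquad t=-1/s .
\]
It is a bijection from solutions on $[t_1,\infty)$ to solutions on $[-1/t_1,0)$, and it preserves the $L^p_{t,x}$ norm. The formula for the Schr\"odinger kernel gives
\[
\mathcal C(e^{it\Delta}f)=e^{is\Delta}g,\qquad\hat g(\xi)=c_nf(-2\xi),
\]
for a constant $c_n$, first for Schwartz functions and then, by continuity, for tempered distributions. Hence $e^{is\Delta}g\in L^p([-1/t_1,0]\times\R^n)$, and for $N\geq2$
\[
\|P_{\le N}e^{is\Delta}g\|_{L^2}\lesssim\|f\|_{L^2(|x|\le4N)}\lesssim_f(\log N)^\beta .
\]
Proposition \ref{finite}, started at $s=-1/t_1$ with data $e^{is\Delta}g$, gives a solution in $L^p([-1/t_1,0]\times\R^n)$. Its inverse transform extends $u$ to $[t_1,\infty)$ with finite $L^p_{t,x}$ norm. Uniqueness and \eqref{scat} follow from the local theory in Section 2.2.
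\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $q_n>2$ with $q_n\le2/(1-\theta)$ and $\frac12-\frac1{q_n}\le\beta$. Let $2\le q<q_n$ and $u_0\in\dot B^0_{2,q}$. Lemma \ref{besov} gives the first condition in \eqref{hyp}. Applied with $R=\exp(2^k)$, $k\geq0$, it bounds the integral in \eqref{hyp} by a multiple of $\sum_k2^{-2\beta k}2^{(1-2/q)k}$, which is finite. So Theorem \ref{general} applies.

Since $L^2\subset\dot B^0_{2,q}$ and $e^{it\Delta}$ is strongly continuous on $\dot B^0_{2,q}$, we have $u\in C(\R;\dot B^0_{2,q})$. Continuous dependence, uniformly in time, follows from the first bound in Lemma \ref{besov} and Section 2.2.
\end{proof}

\end{document}
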